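\documentclass[12pt,notitlepage]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\RR}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On products of subspaces and the cost of multiplication in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu_q(n)$ be the tensor rank of the multiplication of $\mathbb{F}_{q^n}$ over $\mathbb{F}_q$. For every sufficiently large $q$, we show that $\liminf \mu_q(n)/n=2+2/(A(q)-1)$, where $A(q)$ is Ihara's constant. If $q$ is also a square, then $\mu_q(n)/n$ tends to $2+2/(\sqrt q-2)$. The lower bound comes from an inverse theorem for product spaces of small dimension: every multiplication formula with at most $(2+\varepsilon)n$ terms gives rise to a curve of small genus with many rational points.
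\end{abstract}

\section{Introduction}

Given subspaces $A,B$ of a commutative algebra over a field $K$, we write $\spn{AB}$ for the linear span of the products $ab$ with $a\in A$, $b\in B$. When the algebra is a field, the work of Hou, Leung and Xiang \cite{HLX} and of Eliahou and Lecouvey \cite{EL} shows that $\dim\spn{AB}$ obeys the same lower bounds as the size of a sumset. This raises the inverse question. What do $A$ and $B$ look like if $\dim\spn{AB}$ is not much larger than $\dim A+\dim B$?

The expected answer is that they come from an algebraic curve. For subspaces of a function field, a statement of this kind was conjectured in \cite{BCZ} and proved by Couvreur and Z\'emor \cite{CZ}; see also \cite{TW}. There the curve is essentially part of the data. In a finite-dimensional algebra it has to be constructed. This was done for extremal pairs in \cite{BSZV,MZ}, and for small excess in the classical theory of Castelnuovo, Eisenbud and Harris \cite{EH}.

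In this paper, we construct the curve when the excess is linear in the dimension, for the product spaces attached to the following problem. Let $K=\mathbb{F}_q$ and $L=\mathbb{F}_{q^n}$. A \textit{multiplication formula of length} $N$ is an identity
\begin{equation}\label{formula}
xy=\sum_{i=1}^N\varphi_i(x)\psi_i(y)\,w_i\qquad(x,y\in L),
\end{equation}
where $\varphi_i,\psi_i$ are $K$-linear forms on $L$ and $w_i\in L$. The least possible length is the \textit{bilinear complexity}, or tensor rank, $\mu_q(n)$. Set
\[
m_q=\liminf_{n\to\infty}\frac{\mu_q(n)}{n},\qquad M_q=\limsup_{n\to\infty}\frac{\mu_q(n)}{n}.
\]
We refer to \cite{survey} for the history of these constants.

Short formulas are obtained by interpolation on curves, a method due to D.~V. and G.~V. Chudnovsky \cite{CC}. Let $N_q(g)$ be the largest number of places of degree one in a function field of genus $g$ with full constant field $\mathbb{F}_q$, and let $A(q)=\limsup_g N_q(g)/g$ be Ihara's constant. One has $A(q)\le\sqrt q-1$, with equality for squares \cite[Ch.~7]{St}, and $A(q)\to\infty$ with $q$ \cite{Se}. The following upper bounds were obtained in \cite{Ra}, after earlier work in \cite{STV}. They are even achieved by symmetric formulas, in which $\varphi_i=\psi_i$.

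\begin{theorem}[Randriambololona]\label{upper}
If $A(q)>5$, then $m_q\le 2+2/(A(q)-1)$. If $q\ge49$ is a square, then $M_q\le2+2/(\sqrt q-2)$.
\end{theorem}

In the other direction, coding theory gives $m_q\ge2+2/(q-1)$ \cite{STV}. As far as we know, this was the best lower bound for large $q$, and $m_q$ was not known for any $q$. Our main result is that Theorem~\ref{upper} is optimal.

\begin{theorem}\label{main}
There is an absolute constant $q_0$ such that, for all prime powers $q\ge q_0$,
\[
m_q=2+\frac{2}{A(q)-1}.
\]
If moreover $q$ is a square, then
\[
\lim_{n\to\infty}\frac{\mu_q(n)}{n}=2+\frac{2}{\sqrt q-2}.
\]
\end{theorem}

It is deduced from an inverse theorem which holds for every $q$.

\begin{theorem}\label{inverse}
There are absolute constants $\varepsilon>0$ and $n_0$ with the following property. Let $n\ge n_0$, and consider a formula (\ref{formula}) of length $N\le(2+\varepsilon)n$. Then there exist a function field $F$ with full constant field $K$, of genus
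\[
g\le N-2n+1,
\]
a divisor $D$ of degree at most $N-n$, and a linear embedding of $L$ in the Riemann--Roch space $\RR(D)$, such that all but at most $6(N-2n+1-g)$ of the forms $\psi_i$ are nonzero multiples of evaluations at pairwise distinct places of degree one. In particular,
\begin{equation}\label{tradeoff}
N\le N_q(g)+6(N-2n+1-g).
\end{equation}
\end{theorem}

As usual, evaluation at $P$ is the map $f\mapsto(\pi^kf)(P)$, where $\pi$ is a local parameter and $k$ is the coefficient of $P$ in $D$. We have not computed $\varepsilon$, $n_0$ or $q_0$, and the value of $m_q$ for small $q$ remains open.

Section~\ref{sec-tools} collects three linear tools. In Sections~\ref{sec-setting} and \ref{sec-powers}, we turn a formula into a pair of subspaces $A,B$ and study the powers of certain small subspaces of $A$. Each of them produces a curve in Section~\ref{sec-curve}, and Section~\ref{sec-rigid} shows that the curve is always the same. Degrees are estimated in Section~\ref{sec-LS}. The two theorems are proved in Sections~\ref{sec-places} and \ref{sec-asym}.

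\section{Some linear addition theorems}\label{sec-tools}

Unless otherwise indicated, dimensions are taken over $K$.

\subsection{Kneser's theorem}

The next result was proved in \cite{HLX} under a separability hypothesis, which was removed in \cite{BSZK}. We state it in the form obtained by applying it to $\spn{HU}$ and $\spn{HW}$.

\begin{theorem}[Hou, Leung and Xiang; Bachoc, Serra and Z\'emor]\label{kneser}
Let $K\subset F$ be any commutative field extension, and let $U,W\subset F$ be nonzero finite-dimensional subspaces. Let $H$ be the subfield of $F$ stabilizing $\spn{UW}$. Then $H$ is finite over $K$, and
\[
\dim\spn{UW}\ge\dim\spn{HU}+\dim\spn{HW}-\dim H.
\]
\end{theorem}

\subsection{Pl\"unnecke's inequality}

The following argument is due to Petridis \cite{Pe}, and was linearized by Lecouvey \cite{Le}. We repeat it because our algebras have zero divisors.

\begin{lemma}\label{petridis}
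Let $V$ and $B\ne\{0\}$ be finite-dimensional subspaces of a commutative algebra. Let $B'$ be a nonzero subspace of $B$ for which $\mu=\dim\spn{VB'}/\dim B'$ is minimal. Then $\dim\spn{V^iB'}\le\mu^i\dim B'$ for all $i\geq 0$.
\end{lemma}

\begin{proof}
It suffices to show that $\dim\spn{VCB'}\le\mu\dim\spn{CB'}$ for every finite-dimensional $C$. We use induction on $\dim C$. Write $C=C_0\oplus Kc$ and $B''=\{b\in B'\mid cb\in\spn{C_0B'}\}$. Then
\[
\dim\spn{CB'}-\dim\spn{C_0B'}=\dim B'-\dim B''.
\]
Multiplication by $c$ maps $\spn{VB'}/\spn{VB''}$ onto $\spn{VCB'}/\spn{VC_0B'}$. By minimality, the first quotient has dimension at most $\mu(\dim B'-\dim B'')$.
\end{proof}

\subsection{A main tool: killing small modules}

The last lemma rests on the maximal rank argument of Flanders \cite{Fl}. The observation that it yields square-zero operators in a commutative setting is also used in \cite{LLSZ}.

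\begin{lemma}\label{kill}
Let $V,J_0,J_1,J_2$ be finite-dimensional spaces, with bilinear maps $V\times J_0\to J_1$ and $V\times J_1\to J_2$ such that $v(v'f)=v'(vf)$ for all $v,v'\in V$, $f\in J_0$. If $\dim J_1<\dim V$, there is a nonzero $v\in V$ with $v(vJ_0)=\{0\}$.
\end{lemma}

\begin{proof}
Extend scalars to the infinite field $K(u)$. Choose $e\in J_0$ with $\dim Ve$ maximal, and $v\ne0$ with $ve=0$. Let $f\in J_0$. Then $vf\in Ve$, for otherwise $\dim V(e+\lambda f)>\dim Ve$ for all but finitely many scalars $\lambda$. Writing $vf=v'e$, we get $v(vf)=v'(ve)=0$. Finally, we may assume that $v$ is a polynomial in $u$. Its leading coefficient is defined over $K$ and has the same property.
\end{proof}

\section{The product space of a formula}\label{sec-setting}

From now on, we fix a formula (\ref{formula}) and write $N=2n+\gamma$. In the algebra $R=K^N\times L$, consider the $n$-dimensional subspaces
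\[
A=\{(\varphi_1(x),\dots,\varphi_N(x);x)\mid x\in L\},\quad
B=\{(\psi_1(y),\dots,\psi_N(y);y)\mid y\in L\}.
\]
We call the first $N$ entries of $u\in R$ its \textit{coordinates}, and denote the last one by $u_L$. For $I\subset\{1,\dots,N\}$, let $A_I$ and $B_I$ be the subspaces of elements whose coordinates vanish on $I$. The \textit{rank} of $I$ in $A$ is $n-\dim A_I$, and likewise in $B$. We shall use the following properties.

\begin{enumerate}
\item[(P1)] Both $A$ and $B$ project bijectively onto the field $L$.
\item[(P2)] $\dim\spn{A_IB_J}\le N-|I\cup J|$. Indeed, by (\ref{formula}), an element of $\spn{AB}$ is determined by its coordinates.
\item[(P3)] A nonzero element of $A$ or $B$ has at least $n$ nonzero coordinates, hence at most $n+\gamma$ zero ones. Indeed, multiplication by a nonzero element of $L$ has rank $n$.
\item[(P4)] If $I$ has rank $k<n$ in $A$, or in $B$, then $|I|\le k+\gamma+1$. Indeed, adding $n-1-k$ indices to $I$ leaves a nonzero element vanishing on all of them, and (P3) applies.
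\end{enumerate}

In particular $\gamma\ge-1$, by (P4) with $I=\emptyset$.

\medskip

\noindent\textbf{Notation.} Let $\delta>0$ be a sufficiently small absolute constant, and let $n$ be large in terms of $\delta$. Until the end of Section~\ref{sec-places}, we assume
\[
\gamma\le\delta^3n,
\]
and we set $\theta=\lfloor\delta^3n\rfloor+2$, so that $\gamma+2\le\theta$. The constants implied by $O(\cdot)$ are absolute, and independent of $\delta$.

A \textit{window} is a subspace $V=A_I$, where the forms $\varphi_i$, $i\in I$, are linearly independent, and where $r=\dim V=n-|I|$ satisfies $\delta n\le r\le\delta n+2$. Thus $\theta=O(\delta^2r)$. By (P2) and (P3),
\begin{equation}\label{VB}
\dim\spn{VB}\le n+r+\gamma,
\end{equation}
and a nonzero element of $V$ has at most $r+\gamma$ zero coordinates outside $I$.

\begin{lemma}\label{CD}
Let $V$ be a window and $W$ a nonzero subspace of $B$. Then $\dim\spn{VW}\ge\dim W+r-1$.
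\end{lemma}

\begin{proof}
Let $\Omega$ be the set of coordinates which do not vanish identically on $V$. By (P4), we have $|\Omega|\ge n+r-1>n+\gamma$. So $B$ embeds in $K^\Omega$, by (P3). Let $k=\dim W$. Choose $i_1,\dots,i_{k-1}\in\Omega$ and a basis $b_1,\dots,b_k$ of $W$ such that the $i_l$-th coordinate of $b_j$ is $1$ if $j=l$, and $0$ otherwise. Choose $v_l\in V$ with nonzero $i_l$-th coordinate. The $k-1$ products $v_lb_l$ are independent on these coordinates. The space $Vb_k$ vanishes there, and it has dimension $r$ by (P1).
\end{proof}

\section{Powers of a window}\label{sec-powers}

Let $V$ be a window, and fix a nonzero $a\in V$. Let $R_a$ be the quotient of $R$ obtained by deleting the coordinates at which $a$ vanishes. At least $n$ coordinates remain, and $a$ is invertible in $R_a$. By (P1), we may view $V$ and $B$ as subspaces of $R_a$. Set $V_a=a^{-1}V$. This space contains $1$, and its nonzero elements have nonzero component in $L$.

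\begin{proposition}\label{powers}
There exist a subspace $B'\subset B$ of dimension $n'=n-O(\delta r)$, an element $t\in V_a\setminus K$, and the square $z$ of a nonzero element of $V_a$, such that the subspaces $M_i=\spn{V_a^iB'}$ of $R_a$ satisfy:
\begin{enumerate}
\item[(1)] $\dim M_i=n'+ir+O(\delta r)$ for $0\le i\le20$;
\item[(2)] $zM_i\subset M_{i-3}+t^5M_{i-3}$ for $i=9$ and $i=15$;
\item[(3)] for $i=12$ and $i=13$, if $w\in M_i$ and $t^5w\in M_i$, then $zw\in M_{i-3}$;
\item[(4)] $zB\subset M_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $B'$ and $\mu$ as in Lemma~\ref{petridis}, applied in $R$. By Lemma~\ref{CD} and (\ref{VB}),
\[
1+\frac{r-1}{n'}\le\mu\le1+\frac{r+\gamma}{n}.
\]
Hence $n-n'\le n(\gamma+1)/(r+\gamma)=O(\delta r)$, and for $i\le20$,
\begin{equation}\label{upperM}
\dim M_i\le\mu^in'\le n'+ir+O(\delta r).
\end{equation}
Note that $M_0\subset M_1\subset\cdots$, since $1\in V_a$.

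\smallskip\noindent$\bullet$ \textit{Choice of $t$.} By (\ref{upperM}) and (P1), the kernel of $M_{20}\to L$ has dimension $O(r)$. So there is a set $\Sigma$ of $O(r)$ coordinates on which this kernel projects injectively. Choose a set $\Pi$ of $r-1$ coordinates of $R_a$ outside $\Sigma$, and a nonzero $t\in V_a$ vanishing on $\Pi$. Then $t\notin K$, and $t$ has at most $\gamma+1$ zero coordinates outside $\Pi$.

Let $i\le19$. If $w\in M_i$ and $tw=0$, then $w_L=0$ and $w$ is supported on the zeros of $t$. If $w$ also vanishes at the zeros of $t$ outside $\Pi$, then it vanishes on $\Sigma$, so $w=0$. Thus $\dim tM_i\ge\dim M_i-\gamma-1$. Now $tM_i$ vanishes on $\Pi$, whereas by (P4) the projection of $B'\subset M_i$ to $K^\Pi$ has dimension at least $|\Pi|-\gamma-1-(n-n')$. Therefore
\begin{equation}\label{lowerM}
\dim(M_i+tM_i)\ge\dim M_i+r-O(\delta r).
\end{equation}
Together with (\ref{upperM}), this proves (1).

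\smallskip\noindent$\bullet$ \textit{Choice of $z$.} By (1) and (\ref{lowerM}), multiplication by $t$ from $M_i/M_{i-1}$ to $M_{i+1}/M_i$ has kernel and cokernel of dimension $O(\delta r)$, for $1\le i\le19$. Composing these maps and filtering, we see that the same holds for
\[
t^5:M_i/M_{i-5}\longrightarrow M_{i+5}/M_i\qquad(5\le i\le15).
\]
The kernel is $H_i$ and the cokernel is $C_{i+5}$, where
\[
H_i=\{w\in M_i\mid t^5w\in M_i\}/M_{i-5},\qquad C_i=M_i/(M_{i-5}+t^5M_{i-5}).
\]
Set also $G_i=\spn{V_a^iB}/M_i$. By (\ref{VB}) and (1), we have $\dim G_1=O(\delta r)$. Each element of $V_a$ maps $H_i$ to $H_{i+1}$, $C_i$ to $C_{i+1}$ and $G_i$ to $G_{i+1}$, and these maps commute. We apply Lemma~\ref{kill} to $V_a$ and
\[
J_k=C_{9+k}\oplus C_{15+k}\oplus H_{12+k}\oplus H_{13+k}\oplus G_k\qquad(k=0,1,2).
\]
This is legitimate, since $\dim J_1=O(\delta r)<r$. We obtain a nonzero $v\in V_a$ such that $z=v^2$ kills $J_0$, which gives (2), (3) and (4).
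\end{proof}

\section{From a window to a curve}\label{sec-curve}

By a \textit{function field} we mean a finitely generated extension $F$ of $K$ of transcendence degree one. We denote by $K'$ the algebraic closure of $K$ in $F$, and call its elements \textit{constants}. A \textit{ratio} of a subspace of $F$ is a quotient of two of its nonzero elements.

Let $V$ be a window, and let $\alpha:V\to F$ be an injective linear map such that $\alpha(V)$ has a nonconstant ratio. We say that a linear map $\beta:B\to F$ is \textit{compatible} with $\alpha$ if, for each $i\le12$, there is a linear map from the subspace $\spn{V^iB}$ of $R$ to $F$ such that
\[
v_1\cdots v_i\,b\longmapsto\alpha(v_1)\cdots\alpha(v_i)\,\beta(b).
\]
If in addition $\beta\ne0$, we call $(F,\alpha,\beta)$ a \textit{model} of $V$. Multiplying $\alpha$ or $\beta$ by a nonzero element of $F$ gives another model.

\begin{proposition}\label{existence}
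Every window has a model.
\end{proposition}

\begin{proof}
We keep the notation of Proposition~\ref{powers}. Let $x$ be an indeterminate. For $i\ge5$, consider the finitely generated $K[x]$-module
\[
\NN_i=M_i[x]\big/(x-t^5)M_{i-5}[x].
\]
Multiplication by $v\in V_a$ defines $K[x]$-linear maps $\NN_i\to\NN_{i+1}$, which commute with one another. We write $\iota$ for the map defined by $v=1$; it need not be injective or surjective. Substituting $t^5$ for $x$ gives maps $\ev:\NN_i\to R_a$.

\smallskip\noindent\textbf{Step 1: commuting operators.} We first claim that
\begin{align}
&z\NN_{15}\subset\iota^5\NN_{12},\label{coker}\\
&z\text{ kills the kernel of }\iota^5:\NN_i\to\NN_{i+5}\text{ for }i=12,13.\label{ker}
\end{align}
For $w\in M_{15}$, Proposition~\ref{powers}(2) gives $zw=w'+t^5w''$ with $w',w''\in M_{12}$. This is the class of $w'+xw''$ in $\NN_{17}$, whence (\ref{coker}). Next, an element of the kernel in (\ref{ker}) is represented by some $f\in M_i[x]$ of the form $f=(x-t^5)h$, with $h\in M_i[x]$. Comparing coefficients, we get $t^5h\in M_i[x]$. By Proposition~\ref{powers}(3), we have $zh\in M_{i-3}[x]$. Hence $zf$ is zero in $\NN_{i+2}$, as claimed.

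Set $\NN=\NN_{14}$. Given $v\in V_a$ and $f\in\NN$, use (\ref{coker}) to choose $f_v\in\NN_{12}$ with $\iota^5f_v=zvf$, and define
\[
O_vf=zf_v\in\NN.
\]
By (\ref{ker}), this does not depend on the choice of $f_v$. So $O_v$ is a $K[x]$-linear endomorphism of $\NN$, depending linearly on $v$. By (\ref{ker}) again,
\begin{equation}\label{relations}
\sum_kv_kf_k=0\ \text{ in }\NN_{15}\quad\Longrightarrow\quad\sum_kO_{v_k}f_k=0.
\end{equation}
For $u,v\in V_a$, the element $uf_v-vf_u$ of $\NN_{13}$ is killed by $\iota^5$, hence by $z$. This means that $uO_vf=vO_uf$ in $\NN_{15}$. By (\ref{relations}), the operators $O_u$ and $O_v$ commute.

Let $\OO$ be the $K[x]$-algebra generated by the $O_v$. It is commutative, and finite as a $K[x]$-module. We have $\ev(O_vf)=z^2v\ev(f)$, and the map $\ev_L:f\mapsto\ev(f)_L$ is nonzero on $\NN$. Hence there is a homomorphism $\omega:\OO\to L$ with
\[
\omega(x)=t_L^5,\qquad\omega(O_v)=z_L^2v_L,\qquad\ev_L(of)=\omega(o)\ev_L(f).
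\]
Its kernel $\mathfrak m$ is a maximal ideal, and $O_v\notin\mathfrak m$ whenever $v\ne0$.

\smallskip\noindent\textbf{Step 2: the point $\mathfrak m$ lies on a curve.} Let $T$ be the $K[x]$-torsion submodule of $\NN$. It is stable under $\OO$. Every class in $\NN$ is represented either by an element of $M_9$, or by a polynomial whose leading coefficient is outside $M_9$. In the second case, the class is not torsion. Hence $\ev(T)\subset M_9$.

We claim that $\mathfrak m$ lies in the support of $\NN/T$. If not, then $o\NN\subset T$ for some $o\notin\mathfrak m$, so that $\dim\ev_L(T)\ge n'$. Let $p$ be the minimal polynomial of $t_L^5$ over $K$, and let $T_p$ be the $p$-primary part of $T$. The other primary parts are killed by $\ev_L$. So $\ev(T_p)$ is a subspace of $M_9$ of dimension at least $n'$. It vanishes at every coordinate where $p(t^5)$ does not.

The polynomial $p(X^5)$ has at most five roots in $K$. Each of them occurs at most $r+\gamma$ times as a coordinate of $t$, since $t\notin K$. Thus $\ev(T_p)$ vanishes on a set of at least $n-O(r)$ coordinates. By (P4), the projection of $B'\subset M_9$ to these coordinates has dimension at least $n-O(r)$. It follows that $\dim M_9\ge2n-O(r)$. This contradicts Proposition~\ref{powers}(1), and the claim is proved.

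\smallskip\noindent\textbf{Step 3: the model.} Let $\mathfrak p\subset\mathfrak m$ be a minimal prime in the support of $\NN/T$. It is an associated prime of a torsion-free $K[x]$-module, so no nonzero polynomial in $x$ belongs to $\mathfrak p$. The fraction field $F$ of $\OO/\mathfrak p$ is therefore a finite extension of $K(x)$. By Nakayama's lemma, there is a nonzero $\OO$-linear map $\pi:\NN\to F$.

For $v\in V_a$, let $\tilde v$ be the image of $O_v/O_1$ in $F$. The map $v\mapsto\tilde v$ is linear and injective. For $w\in M_{13}$, (\ref{relations}) gives $O_v(w)=O_1(vw)$, whence
\begin{equation}\label{equiv}
\pi(vw)=\tilde v\,\pi(w).
\end{equation}
Since $M_{14}$ generates $\NN$, there is some $b\in B'$ with $\pi(b)\ne0$. Then $\tilde t^{\,5}\pi(b)=\pi(t^5b)=x\pi(b)$, so $\tilde t$ is nonconstant.

Define $\alpha(av)=\tilde v$ for $v\in V_a$, and $\beta(b)=\pi(zb)$ for $b\in B$. The latter makes sense by Proposition~\ref{powers}(4), and $\beta$ is nonzero on $B'$ by (\ref{equiv}). For $i\le12$, the map $w\mapsto a^{-i}zw$ sends $\spn{V^iB}$ into $M_{14}$. Composing it with $\pi$ and using (\ref{equiv}), we see that $\beta$ is compatible with $\alpha$.
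\end{proof}

\section{Rigidity of models}\label{sec-rigid}

\begin{lemma}\label{rigid}
Let $(F,\alpha,\beta)$ be a model of a window $V$.
\begin{enumerate}
\item[(1)] The map $\beta$ is injective, and there is a nonconstant $s\in F$ such that $\dim(\beta(B)+s\beta(B))\le n+\theta$.
\item[(2)] Every $K'$-line in $F$ meets $\alpha(V)$ in dimension at most $2\theta$. For every nonzero finite-dimensional $Y\subset F$, we have $\dim\spn{\alpha(V)Y}\ge\dim Y+r-2\theta$.
\item[(3)] Every map $B\to F$ compatible with $\alpha$ is an $F$-multiple of $\beta$.
\item[(4)] The ratios of $\alpha(V)$ and those of $\beta(B)$ generate the same field.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=A_I$, $U=\beta(B)$ and $k=\dim U$. Complete the $\varphi_i$, $i\in I$, to a basis of the dual of $L$ by $r$ further forms $\varphi_i$. Let $v_1,\dots,v_r$ be the basis of $V$ dual to these $r$ forms. After renumbering, $s=\alpha(v_1)/\alpha(v_2)$ is nonconstant. As $v_1$ and $v_2$ have $n-2$ common zero coordinates, (P2) gives $\dim(v_1B+v_2B)\le n+\theta$. The map $\spn{VB}\to F$ kills $v_2\ker\beta$, which has dimension $n-k$. Hence
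\[
\dim(U+sU)\le k+\theta.
\]
So the space of those $u$ with $u,su,\dots,s^ju\in U$ has dimension at least $k-j\theta$. Consequently, $U$ contains a geometric progression of ratio $s$ with at least $k/\theta$ nonzero terms.

Let $\kappa$ be the largest dimension of the intersection of $\alpha(V)$ with a $K'$-line. The terms of the progression are independent over $K'$, so
\begin{equation}\label{kappa}
\kappa k/\theta\le\dim\spn{\alpha(V)U}.
\end{equation}
For any subfield $H$ with $K\subset H\subset K'$, we have $\dim\spn{H\alpha(V)}-\dim H\ge r-\kappa$. Thus Theorem~\ref{kneser} gives, for all nonzero finite-dimensional $Y\subset F$,
\begin{equation}\label{knes}
\dim\spn{\alpha(V)Y}\ge\dim Y+r-\kappa.
\end{equation}

Assume that $\ker\beta\ne\{0\}$. By (\ref{VB}) and Lemma~\ref{CD} applied to $\ker\beta$,
\[
r\le\dim\spn{\alpha(V)U}\le(n+r+\gamma)-(n-k+r-1)\le k+\theta.
\]
Then $k\ge\theta$, so $\kappa\le2\theta$ by (\ref{kappa}). Now (\ref{knes}) with $Y=U$ gives $r\le3\theta$, which is false. Hence $k=n$, and (1) holds. By (\ref{kappa}) and (\ref{VB}) we get $\kappa\le2\theta$, and (2) follows from (\ref{knes}).

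If $\beta'$ is compatible with $\alpha$, then so is $\beta'-\lambda\beta$ for each $\lambda\in F$. For a suitable $\lambda$ this map is not injective, so it is zero by (1). This proves (3).

For (4), we may assume $1\in\alpha(V)$. Let $F_0=K(\alpha(V))$. For any $F_0$-linear form $\pi:F\to F_0$, the map $\pi\beta$ is compatible with $\alpha$, and is therefore zero or injective. Hence $\beta(B)$ spans a line over $F_0$. Conversely, let $v,v'\in V$ be nonzero. As $\dim\spn{VB}<2n$, there are nonzero $b,b'\in B$ with $vb=v'b'$. Thus $\alpha(v)/\alpha(v')=\beta(b')/\beta(b)$.
\end{proof}

Fix a nonzero $b_0\in B$. By Lemma~\ref{rigid}(4), after rescaling $\alpha$ and $\beta$ and shrinking $F$, any model can be \textit{normalized} so that $\beta(b_0)=1$ and $F=K(\beta(B))$.

\begin{proposition}\label{unique}
If $(F,\alpha,\beta)$ and $(F',\alpha',\beta')$ are normalized models of the same window, there is a $K$-isomorphism $F\to F'$ carrying $\beta$ to $\beta'$.
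\end{proposition}

\begin{proof}
We use the notation of Proposition~\ref{powers}, and rescale so that $\alpha(a)=1$ and $\alpha'(a)=1$. For $v\in V_a$, set $\tilde v=(\alpha(av),\alpha'(av))\in F\times F'$, and let $\widetilde V$ be the space of these elements. Let $\tilde z$ be the corresponding image of the square $z$. It is invertible.

An element of $\spn{V^{11}B}$ which vanishes in $R_a$ is killed by $a$ in $R$. By compatibility in degree $12$, its images in $F$ and $F'$ are zero. We thus get a linear map $\rho:M_{11}\to F\times F'$ which agrees with $(\beta,\beta')$ on $B'$, and satisfies $\rho(vw)=\tilde v\rho(w)$ for $w\in M_{10}$.

Let $Y=\rho(M_6)$. By Proposition~\ref{powers}(1) and (2),
\[
\tilde z\spn{\widetilde V^3Y}\subset Y+\tilde t^{\,5}Y,\qquad\dim(Y+\tilde t^{\,5}Y)\le\dim Y+5r+O(\delta r).
\]
By induction, $\tilde z^k\spn{\widetilde V^{3k}Y}\subset Y+\tilde t^{\,5}Y+\dots+\tilde t^{\,5k}Y$ for all $k$. Since $Y$ contains an invertible element, it follows that
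\begin{equation}\label{slow}
\dim\spn{\widetilde V^{3k}}\le\dim Y+k(5r+O(\delta r)).
\end{equation}
Assume that some $\spn{\widetilde V^l}$ contains an element $(0,f')$ with $f'\ne0$. Then, for $3k>l$, Lemma~\ref{rigid}(2) gives
\[
\dim\spn{\widetilde V^{3k}}\ge\dim\spn{\alpha(V)^{3k}}+\dim\spn{\alpha'(V)^{3k-l}}\ge(6k-l)(r-2\theta).
\]
This contradicts (\ref{slow}) for large $k$. The same argument applies with $F$ and $F'$ interchanged. So the algebra $K[\widetilde V]$ is the graph of an isomorphism $K[\alpha(V)]\to K[\alpha'(V)]$. By Lemma~\ref{rigid}(4), it extends to an isomorphism $F\to F'$. By Lemma~\ref{rigid}(3) and the normalization, it carries $\beta$ to $\beta'$.
\end{proof}

\begin{corollary}\label{global}
There exist a function field $F$ and an embedding $\beta:B\to F$ such that every window of dimension $\lceil\delta n\rceil+1$ has a normalized model of the form $(F,\alpha,\beta)$.
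\end{corollary}

\begin{proof}
By the exchange lemma, any two independent sets of indices of the same size are joined by a sequence of exchanges of one index. So it suffices to compare normalized models of $A_I$ and $A_{I'}$ when $I$ and $I'$ differ by one exchange. Either $A_I=A_{I'}$, or $A_{I\cup I'}$ is a window of dimension $\lceil\delta n\rceil$. In the latter case, both models restrict to models of $A_{I\cup I'}$, since a nonconstant ratio survives by Lemma~\ref{rigid}(2). In either case, Proposition~\ref{unique} applies.
\end{proof}

From now on, we identify $B$ with its image in this field $F$.

\section{Linearizing an argument of Lev and Smeliansky}\label{sec-LS}

Lev and Smeliansky \cite{LS} proved Freiman's $3k-4$ theorem by reducing a set of integers modulo its diameter and applying Kneser's theorem. Couvreur and Z\'emor \cite{CZ} replaced this reduction by the passage from $K$ to a rational subfield $K(y)$. We need an asymmetric form of their argument.

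Degrees of places and divisors are taken over $K$. For a nonzero finite-dimensional subspace $W\subset F$, let $D_W$ be the smallest divisor with $W\subset\RR(D_W)$, and set $\deg W=\deg D_W$. A \textit{full ratio} of $W$ is a nonconstant ratio $y=u_1/u_0$, with $u_0,u_1\in W$, whose pole divisor is $E=D_W+\dv(u_0)$. In that case $[F:K(y)]=\deg E=\deg W$.

\begin{lemma}\label{pencil}
Let $y$ be a full ratio of $W$, with pole divisor $E$, and let $U\subset F$ be a nonzero finite-dimensional subspace. Then
\begin{enumerate}
\item[(1)] $\dim_{K(y)}K(y)\spn{UW}\le\dim\spn{UW}-\dim U$;
\item[(2)] $\dim_{K(y)}K(y)U\ge\dim U-\dim(U\cap\RR(D_U-E))$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $u$ runs over a basis of $U$, the elements $uu_1\otimes1-uu_0\otimes y$ lie in the kernel of $\spn{UW}\otimes K(y)\to F$. They are independent over $K(y)$, because their coefficients of $y$ are independent over $K$. This gives (1).

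Let $f_1,\dots,f_k\in U$ be independent modulo $\RR(D_U-E)$. If they were dependent over $K(y)$, we could write $\sum p_j(1/y)f_j=0$ with polynomials $p_j$ not all vanishing at $0$. Taking valuations at the places of $E$, we would get $\sum p_j(0)f_j\in\RR(D_U-E)$. This contradiction proves (2).
\end{proof}

\begin{proposition}\label{degrees}
For every set $J$ of at most $n/2$ indices,
\[
\dim B_J-\theta\le\deg B_J\le n+\gamma-|J|.
\]
\end{proposition}

\begin{proof}
By (P3), the forms $\varphi_i$ with $i\notin J$ span the dual of $L$. So there is a window $A_I$ of dimension $r=\lceil\delta n\rceil+1$ with $I\cap J=\emptyset$. Let $U\subset F$ be its image in the model given by Corollary~\ref{global}, and let $W=B_J\subset F$. The ratios of $U$ generate $F$. By (P2) and compatibility,
\begin{equation}\label{UW}
\dim\spn{UW}\le n+r+\gamma-|J|\le\dim W+r+\theta.
\end{equation}

We now replace $K$ by a large finite extension of degree prime to $[K':K]$, and extend scalars in $F,B,U,W$. Then $F$ remains a field, and dimensions and degrees are unchanged. We shall only use (\ref{UW}), the fact that the ratios of $U$ generate $F$, and the inequality $\dim(B+sB)\le n+\theta$ of Lemma~\ref{rigid}(1). All three are preserved.

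The last one implies that a $K'$-line meets $B$ in dimension at most $\theta$. Indeed, if the intersection has dimension $\kappa$, then for all $j$,
\[
(j+1)\kappa\le\dim(B+sB+\dots+s^jB)\le n+j\theta.
\]
In particular $\deg W>0$, and clearly $\deg U>0$. Both spaces have full ratios. Indeed, once $u_0\in W$ is chosen, $u_1$ only has to avoid at most $\deg W$ proper subspaces, one for each place of $D_W+\dv(u_0)$. This is possible since $K$ is large, and the same applies to $U$.

We claim that $\deg U<\deg W$. Otherwise, let $x$ be a full ratio of $U$, with pole divisor $E$. The divisor $D_W-E$ has degree at most $0$, so $\RR(D_W-E)$ is contained in a $K'$-line. By Lemma~\ref{pencil} and (\ref{UW}),
\[
\dim W-\theta\le\dim_{K(x)}K(x)W\le\dim\spn{UW}-\dim W\le r+\theta.
\]
This is false, since $\dim W\ge n/2$.

Let $y$ be a full ratio of $W$, and set $k=K(y)$, $\overline U=kU$, $\overline W=kW$. By the claim, Lemma~\ref{pencil} and (\ref{UW}),
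\[
\dim_k\overline U=r,\qquad\dim_k\overline W\ge\dim W-\theta,\qquad\dim_k\spn{\overline U\,\overline W}\le\dim W+\theta.
\]
As $[F:k]=\deg W$, the middle inequality gives the required lower bound.

Apply Theorem~\ref{kneser} over $k$, and let $H$ be the stabilizer of $\spn{\overline U\,\overline W}$. We obtain $\dim_k\spn{H\overline U}-\dim_kH\le2\theta$. If $\spn{H\overline U}$ had dimension at least $2$ over $H$, this would give $r\le4\theta$, which is false. So $H$ contains the ratios of $U$, whence $H=F$ and $\spn{\overline U\,\overline W}=F$. Finally, by Lemma~\ref{pencil}(1) and (\ref{UW}),
\[
\deg W=[F:k]\le\dim\spn{UW}-r\le n+\gamma-|J|,
\]
as desired.
\end{proof}

\section{Counting places of degree one}\label{sec-places}

Set $D=D_B$ and $d=\deg D$. For $|J|\le n/2$, the \textit{base divisor} of $J$ is the effective divisor $E(J)=D-D_{B_J}$. It increases with $J$. We denote its degree by $e(J)$, and write $\rk J$ for the rank of $J$ in $B$. By Proposition~\ref{degrees},
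\begin{equation}\label{lowere}
e(J)\ge|J|-\sigma,\qquad\text{where }\sigma=n+\gamma-d\ge0.
\end{equation}
Thus, large sets of indices have nearly as many base points as they have elements. We now pass from this to individual indices.

\begin{lemma}\label{count}
Let $c\ge0$ be an integer such that $e(J)\le\rk J+c$ whenever $|J|\le n/2$. Set $\Delta=\sigma+c$, and assume $5\Delta+2\le n/2$. Then all but at most $6\Delta$ of the forms $\psi_i$ are nonzero multiples of evaluations at pairwise distinct places of degree one.
\end{lemma}

\begin{proof}
By (\ref{lowere}) and the hypothesis,
\begin{equation}\label{null}
|J|-\rk J\le\Delta\qquad\text{whenever }|J|\le n/2.
\end{equation}
Call an index $i$ \textit{good} if $E(\{i\})$ contains a place $P_i$ of degree one, and \textit{bad} otherwise. Evaluation at a place is nonzero on $B$, by the minimality of $D$. So, if $i$ is good, then $\psi_i$ and evaluation at $P_i$ have the same kernel.

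Assume that there are $5\Delta+1$ bad indices. By (\ref{null}), they contain a set $J$ of size $j\ge4\Delta+1$ whose forms $\psi_i$ are independent. Consider the pairs $(P,k)$ with $k\ge1$ and $kP\le E(J)$, and give such a pair the weight $\deg P$. The total weight is $e(J)$.

For $J'\subset J$, we have $kP\le E(J')$ if and only if the annihilator of $B\cap\RR(D-kP)$ in the dual of $B$ lies in the span of the $\psi_i$, $i\in J'$. By independence, this holds exactly when $J'$ contains a certain nonempty subset of $J$, which we call the \textit{support} of $(P,k)$.

Let $S$ be the total weight of the pairs whose support has one element, and let $J_1$ be the union of these supports. Each $i\in J_1$ contributes $e(\{i\})$ to $S$, and $e(\{i\})\ge2$ since $i$ is bad. Hence
\[
2|J_1|\le S\le e(J_1)\le|J_1|+c,
\]
so that $S\le2c$. Now average (\ref{lowere}) over all subsets $J'$ of $J$. A support of size $l$ lies in a proportion $2^{-l}$ of them. We get
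\[
\frac j2-\sigma\le\frac S2+\frac{e(J)-S}{4}\le\frac{j+3c}{4}.
\]
Thus $j\le4\Delta$, a contradiction. So there are at most $5\Delta$ bad indices.

Finally, keep one good index $i$ for each of the places $P_i$. At most $\Delta$ good indices are discarded. For otherwise, $\Delta+1$ of them, together with the indices kept for their places, would violate (\ref{null}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
Take $\varepsilon=\delta^3$. We apply Lemma~\ref{count} twice.

The lower bound in Proposition~\ref{degrees} shows that $c=d-n+\theta$ is admissible, with $\Delta=\gamma+\theta\le2\theta$. Since $N>12\theta$, the field $F$ has a place of degree one over $K$. Hence its full constant field is $K$. Let $g$ be its genus.

For $|J|\le n/2$, we have $\dim B_J\ge n-|J|$ and $\deg B_J\le n+\gamma-|J|$. So $\dim B_J>1+\frac12\deg B_J$, and Clifford's theorem \cite[Theorem~1.6.13]{St} gives $\deg B_J\ge2g-1$. By the Riemann--Roch theorem,
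\[
n-\rk J=\dim B_J\le\deg B_J+1-g=d-e(J)+1-g.
\]
Hence $c=d+1-g-n$ is admissible as well, and it is nonnegative by the case $J=\emptyset$. This time,
\[
0\le\Delta=\gamma+1-g=N-2n+1-g.
\]
Since $d\le n+\gamma=N-n$, all the assertions follow from Lemma~\ref{count}.
\end{proof}

\noindent\textbf{Remark.} For $N=2n-1$, the theorem gives $g=0$ and no exceptional index, so that $2n-1\le q+1$. For $n\ge n_0$, this is the classical condition of Winograd \cite{Wi} and de Groote \cite{dG}. For $N=2n$, it shows that either $2n\le q+7$, or some elliptic curve over $K$ has at least $2n$ rational points. This is a partial converse to the construction of Shokrollahi \cite{Sh}.

\section{Asymptotic complexity}\label{sec-asym}

We first derive a lower bound which holds for all $q$.

\begin{corollary}\label{lower}
Let $\varepsilon$ be as in Theorem~\ref{inverse}. For every prime power $q$,
\[
m_q\ge2+\min\left\{\varepsilon,\ \frac{2}{\max(A(q),6)-1}\right\}.
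\]
\end{corollary}

\begin{proof}
Let $\lambda>\max(A(q),6)$. There is a constant $C$ such that $N_q(g)\le\lambda g+C$ for all $g$. Let $n\ge n_0$, and assume that $N=\mu_q(n)\le(2+\varepsilon)n$. Since $N-2n+1-g\ge0$, inequality (\ref{tradeoff}) gives
\[
N\le\lambda g+C+\lambda(N-2n+1-g)=\lambda(N-2n+1)+C.
\]
Hence $N\ge(2\lambda n-\lambda-C)/(\lambda-1)$. Let $n$ tend to infinity, and then let $\lambda$ decrease to $\max(A(q),6)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As $A(q)\to\infty$, there is a $q_0\ge49$ such that $A(q)\ge\max(6,1+2/\varepsilon)$ for all $q\ge q_0$. For these $q$, Corollary~\ref{lower} gives $m_q\ge2+2/(A(q)-1)$, and Theorem~\ref{upper} gives the reverse inequality. If $q$ is a square, then $A(q)=\sqrt q-1$, and Theorem~\ref{upper} shows that $M_q\le m_q$.
\end{proof}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item[$(i)$] The upper bounds of Theorem~\ref{upper} hold for symmetric formulas, and our lower bound holds for all formulas. So Theorem~\ref{main} remains true for the symmetric bilinear complexity.
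\item[$(ii)$] For every $q\ge q_0$, square or not, we get $m_q\ge2+2/(\sqrt q-2)$. Moreover $A(q)=m_q/(m_q-2)$. Thus, for large $q$, any construction of asymptotically short multiplication formulas, by whatever method, proves the existence of curves with many rational points.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BCZ} \textsc{C. Bachoc, A. Couvreur and G. Z\'emor,} \textit{Towards a function field version of Freiman's theorem}, Algebraic Combin. \textbf{1} (2018), 501--521.

\bibitem{BSZV} \textsc{C. Bachoc, O. Serra and G. Z\'emor,} \textit{An analogue of Vosper's theorem for extension fields}, Math. Proc. Cambridge Philos. Soc. \textbf{163} (2017), 423--452.

\bibitem{BSZK} \textsc{C. Bachoc, O. Serra and G. Z\'emor,} \textit{Revisiting Kneser's theorem for field extensions}, Combinatorica \textbf{38} (2018), 759--777.

\bibitem{survey} \textsc{S. Ballet, J. Chaumine, J. Pieltant, M. Rambaud, H. Randriambololona and R. Rolland,} \textit{On the tensor rank of multiplication in finite extensions of finite fields and related issues in algebraic geometry}, Russian Math. Surveys \textbf{76} (2021), 29--89.

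\bibitem{CC} \textsc{D. V. Chudnovsky and G. V. Chudnovsky,} \textit{Algebraic complexities and algebraic curves over finite fields}, J. Complexity \textbf{4} (1988), 285--316.

\bibitem{CZ} \textsc{A. Couvreur and G. Z\'emor,} \textit{Freiman's $3k-4$ theorem for function fields}, arXiv:2408.00183.

\bibitem{EL} \textsc{S. Eliahou and C. Lecouvey,} \textit{On linear versions of some addition theorems}, arXiv:0802.3523.

\bibitem{Fl} \textsc{H. Flanders,} \textit{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{dG} \textsc{H. F. de Groote,} \textit{Characterization of division algebras of minimal rank and the structure of their algorithm varieties}, SIAM J. Comput. \textbf{12} (1983), 101--117.

\bibitem{EH} \textsc{J. Harris,} with the collaboration of \textsc{D. Eisenbud,} \textit{Curves in projective space}, Presses de l'Universit\'e de Montr\'eal, 1982.

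\bibitem{HLX} \textsc{X. D. Hou, K. H. Leung and Q. Xiang,} \textit{A generalization of an addition theorem of Kneser}, J. Number Theory \textbf{97} (2002), 1--9.

\bibitem{Le} \textsc{C. Lecouvey,} \textit{Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica \textbf{34} (2014), 331--358.

\bibitem{LS} \textsc{V. F. Lev and P. Y. Smeliansky,} \textit{On addition of two distinct sets of integers}, Acta Arith. \textbf{70} (1995), 85--91.

\bibitem{LLSZ} \textsc{J. Li, C. Luo, X. Song and Y. Zeng,} \textit{Linear bounds and sharp exponential growth for commuting matrix algebra}, arXiv:2611.08135.

\bibitem{MZ} \textsc{D. Mirandola and G. Z\'emor,} \textit{Critical pairs for the product Singleton bound}, IEEE Trans. Inform. Theory \textbf{61} (2015), 4928--4937.

\bibitem{Pe} \textsc{G. Petridis,} \textit{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.

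\bibitem{Ra} \textsc{H. Randriambololona,} \textit{Bilinear complexity of algebras and the Chudnovsky--Chudnovsky interpolation method}, J. Complexity \textbf{28} (2012), 489--517.

\bibitem{Se} \textsc{J.-P. Serre,} \textit{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris \textbf{296} (1983), 397--402.

\bibitem{Sh} \textsc{M. A. Shokrollahi,} \textit{Optimal algorithms for multiplication in certain finite fields using elliptic curves}, SIAM J. Comput. \textbf{21} (1992), 1193--1198.

\bibitem{STV} \textsc{I. E. Shparlinski, M. A. Tsfasman and S. G. Vl\u{a}du\c{t},} \textit{Curves with many points and multiplication in finite fields}, Lecture Notes in Math. \textbf{1518}, Springer, 1992, 145--169.

\bibitem{St} \textsc{H. Stichtenoth,} \textit{Algebraic function fields and codes}, 2nd edition, Springer, 2009.

\bibitem{TW} \textsc{N. Tan{\i}sal{\i} and M. Wessel,} \textit{High dimensional Riemann--Roch spaces in linear spaces with small squares}, arXiv:2609.06822.

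\bibitem{Wi} \textsc{S. Winograd,} \textit{On multiplication in algebraic extension fields}, Theoret. Comput. Sci. \textbf{8} (1979), 359--377.

\end{thebibliography}
\end{document}
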